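\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}

\title{Undirected Vertex-connectivity Augmentation \\ with Additive Error One in the Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The vertex-connectivity augmentation problem asks for a minimum number of new edges that make a given undirected graph $k$-connected. When $k$ is part of the input, its complexity is a long-standing open question. In the complement graph it is a restricted matching problem, and the case $k=n-3$ is the square-free $2$-matching problem. We solve the problem up to one unit of connectivity. For every graph and every $k$, we find in polynomial time a $k$-connected augmentation that has no more edges than an optimal $(k+1)$-connected augmentation. Consequently, the largest connectivity attainable with a given number of new edges can be approximated within an additive error of one. The algorithm rounds the min-max formula of Frank and Jord\'an for directed graphs. Its main ingredient is a structure theorem for the instances in which no edge can be added without loss.
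\end{abstract}

\section{Introduction}

\subsection{Restricted Matchings and Connectivity Augmentation}

A {\em $2$-matching} is an edge set of maximum degree at most two. Forbidding short cycles in a $2$-matching leads to problems near the limit of what matching techniques can solve. For triangles, Hartvigsen~\cite{Har} solved the unweighted problem, and Kobayashi~\cite{Kob} solved the weighted problem when the forbidden triangles are edge-disjoint. M\"omke~\cite{Mom} recently removed the latter assumption. For cycles of length at most four, which is another question highlighted in~\cite{Kob}, Noguchi and Terao~\cite{NT} gave an approximation scheme.

The problem with forbidden squares belongs to an infinite sequence of problems. Call an edge set {\em $t$-sparse} if it contains no complete bipartite graph $K_{a,b}$ with $a,b\ge 1$ and $a+b=t+2$. The $1$-sparse sets are the matchings, and the $2$-sparse sets are the square-free $2$-matchings. A graph on $n$ vertices is $k$-connected if and only if the edge set of its complement is $(n-k-1)$-sparse. Finding a largest $t$-sparse subgraph is therefore the same as the {\em vertex-connectivity augmentation problem}: make a graph $k$-connected by adding as few edges as possible, where any two vertices may be joined. See B\'erczi and Kobayashi~\cite{BK} for this correspondence.

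Eswaran and Tarjan~\cite{ET} solved the augmentation problem for $k=2$, and Watanabe and Nakamura~\cite{WN} solved it for $k=3$. Jackson and Jord\'an~\cite{JJ05} gave a polynomial-time algorithm for every fixed $k$. V\'egh~\cite{Veg} gave one for arbitrary $k$ when the input graph is already $(k-1)$-connected. The general problem is known neither to be polynomially solvable nor to be NP-hard. There are algorithms that exceed the optimum by $O(k^2)$ edges~\cite{IN,JJ00}.

For directed graphs, Frank and Jord\'an~\cite{FJ} proved a min-max formula and gave a polynomial-time algorithm. Applying it to the bidirected graph and forgetting the directions gives $k$-connectivity with at most twice the optimal number of edges. If we may use only the optimal number of edges, the same method guarantees connectivity $\lfloor k/2\rfloor$.

\subsection{Our Results}

Let $G=(V,E)$ be a simple undirected graph with $n$ vertices. For $k\le n-1$, let $\opt_k(G)$ be the minimum number of new edges that make $G$ $k$-connected. Let $\tau_k(G)$ be the Frank--Jord\'an bound, defined in (\ref{eq:tau}) below. By~\cite{FJ}, it equals the minimum number of new arcs that make the bidirected version of $G$ $k$-connected. Our main result is the following.

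\begin{theorem}\label{thm:main}
Given $G$ and an integer $1\le k\le n-2$, one can find in polynomial time an edge set $F$ such that $G+F$ is $k$-connected and $|F|\le \frac12\tau_{k+1}(G)$. In particular,
\[
\tfrac12\,\tau_k(G)\ \le\ \opt_k(G)\ \le\ |F|\ \le\ \tfrac12\,\tau_{k+1}(G)\ \le\ \opt_{k+1}(G).
\]
\end{theorem}

Thus the undirected optima interlace with the halves of the directed optima. The algorithm is deterministic, $k$ is part of the input, and no assumption is made on the connectivity of $G$.

Running the algorithm for every $k$ and keeping the best output within a given budget yields the following.

\begin{corollary}\label{cor:budget}
Given $G$ and an integer $B\ge0$, let $\kappa^*$ be the largest vertex-connectivity attainable by adding at most $B$ edges. In polynomial time, one can add at most $B$ edges to $G$ and attain vertex-connectivity at least $\kappa^*-1$.
\end{corollary}

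Any better guarantee in Corollary~\ref{cor:budget} would solve the augmentation problem exactly, which we do not achieve. In terms of restricted matchings, Theorem~\ref{thm:main} reads as follows.

\begin{corollary}
Given a graph and an integer $t\ge1$, one can find in polynomial time a $(t+1)$-sparse edge set that is at least as large as every $t$-sparse edge set.
\end{corollary}

\subsection{Key Ingredient: Hubs of a Dual Solution}

We add edges one at a time. Since an edge counts as two arcs, there is no loss if it decreases the directed optimum by two. When no such edge exists, we have to accept a decrease of one, and the task is to bound the number of these lossy steps.

For this purpose we maintain an optimal dual solution. It is a family of pairs of vertex sets, which we call {\em hubs}. Raising $k$ by one raises the value of each hub by one, so we can afford one lossy step per hub. The key statement, Proposition~\ref{prop:key}, says that a lossy step can always be chosen so that the number of hubs of a certain kind decreases.

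To prove it, we consider one dual solution for each possible lossy step. If none of them has fewer such hubs, a parity argument and a dimension count determine the sum of all these solutions. A comparison of the sizes of vertex sets then contradicts the value of the sum.

The uncrossing of set pairs that we use is standard~\cite{FJ,FV,Veg}. Our size comparisons are in the spirit of Mader's work on critical edges~\cite{Mad}. Combining one certificate for each edge is an idea that appears in the proof of the Frank--Jord\'an theorem, and it is analogous to the use of factor-critical graphs in matching theory.

\subsection{Organization of the Paper}

Section~\ref{sec:pairs} introduces set pairs and states Proposition~\ref{prop:key}. Section~\ref{sec:blocked} studies the instances that admit no lossless step, and Section~\ref{sec:proof} proves the proposition. Section~\ref{sec:algo} gives the algorithm and proves Theorem~\ref{thm:main}. Open questions are collected in Section~\ref{sec:concl}. The proofs of three routine lemmas are in the appendix.

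\section{Set Pairs and Normal Families}\label{sec:pairs}

A {\em link} is an unordered pair of distinct nonadjacent vertices of $G$, and an {\em arc} is a link with an orientation. The reverse of an arc $f$ is denoted by $\bar f$. A {\em pair} $X=(X^-,X^+)$ consists of two disjoint nonempty vertex sets with no edge of $G$ between them. We identify $X$ with the arc set $X^-\times X^+$. Its {\em mirror} is $\bar X=(X^+,X^-)$. We write $X\le Y$, and say that $X$ is {\em below} $Y$, if $X^-\subseteq Y^-$ and $X^+\supseteq Y^+$. Taking mirrors reverses this order.

Two pairs are {\em dependent} if they share an arc, that is, if $X^-\cap Y^-\ne\emptyset$ and $X^+\cap Y^+\neq\emptyset$. Otherwise they are {\em independent}. A family is {\em independent} if its members are pairwise independent. The members of a chain have a common arc, whereas $X$ and $\bar X$ are always independent. Dependent pairs that are not comparable are said to {\em cross}.

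For dependent $X$ and $Y$, define the pairs
\[
X\wedge Y=(X^-\cap Y^-,\,X^+\cup Y^+),\qquad X\vee Y=(X^-\cup Y^-,\,X^+\cap Y^+).
\]
Their characteristic vectors satisfy
\begin{equation}\label{eq:sub}
\chi_{X\wedge Y}+\chi_{X\vee Y}\le \chi_X+\chi_Y .
\end{equation}
The inequality is strict exactly at the {\em lost} arcs. These are the arcs $(u,v)\in X$ with $u\notin Y^-$ and $v\notin Y^+$, and the arcs with the same property after exchanging $X$ and $Y$. A family is {\em closed} if it contains $X\wedge Y$ and $X\vee Y$ for any two dependent members $X,Y$. It is {\em symmetric} if it contains the mirror of each member.

For an integer $j\le n-1$, let $p_j(X)=j-|V\setminus(X^-\cup X^+)|$, and define
\begin{equation}\label{eq:tau}
\tau_j(G)=\max\Big\{\sum_{X\in\cI}p_j(X)\ \Big|\ \cI\text{ is an independent family}\Big\}.
\end{equation}
For a multiset $D$ of arcs, $D(X)$ is the number of its arcs in $X$. For a multiset $F$ of links, $F(X)$ is the number of its links between $X^-$ and $X^+$.

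If $F(X)\ge p_j(X)$ for all pairs $X$, then $G+F$ has no separator of size less than $j$, and so it is $j$-connected. Conversely, suppose that $F(X)<p_j(X)$. Since $p_j(X)\le|X^-|+|X^+|-1\le|X^-||X^+|$, there is $(a,b)\in X$ with $ab\notin F$. Delete the vertices outside $X^-\cup X^+$, and delete one end other than $a$ and $b$ of each link counted by $F(X)$. This separates $a$ from $b$ by fewer than $j$ vertices. Since a link is counted by at most two members of an independent family, we obtain
\begin{equation}\label{eq:weak}
\tau_j(G)\le 2\,\opt_j(G).
\end{equation}

From now on, fix $k\le n-2$ and put $d=n-k\ge2$. We write
\[
p(X)=p_k(X)=|X^-|+|X^+|-d,\qquad q_F(X)=p(X)-F(X).
\]
A function $q$ is {\em supermodular} if $q(X)+q(Y)\le q(X\wedge Y)+q(X\vee Y)$ for all dependent $X,Y$. The function $p$ satisfies this with equality, so $q_F$ is supermodular by (\ref{eq:sub}). We say that $D$ {\em covers $q$ on} a family $\cN$ if $D(X)\ge q(X)$ for all $X\in\cN$.

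\begin{theorem}[Frank and Jord\'an~\cite{FJ}]\label{thm:FJ}
Let $q$ be an integer-valued supermodular function on a closed family $\cN$. The minimum size of a multiset of arcs that covers $q$ on $\cN$ equals the maximum of $\sum_{X\in\cI}q(X)$ over the independent families $\cI\subseteq\cN$.
\end{theorem}

Let $\tau(F)$ be this common value for $q_F$ and the family of all pairs. Then $\tau(\emptyset)=\tau_k(G)$, and $G+F$ is $k$-connected if $\tau(F)=0$. A link $e$ is {\em safe} for $F$ if $\tau(F+e)=\tau(F)-2$.

An independent family $\cP$ is {\em optimal for $F$} if $\sum_{P\in\cP}q_F(P)=\tau(F)$. It is {\em normal for $F$} if, in addition, $q_F$ is positive on $\cP$ and
\begin{equation}\label{eq:normal}
P_1\le \bar P_2\quad\text{whenever $P_1,P_2\in\cP$ and $P_1,\bar P_2$ are dependent.}
\end{equation}

\begin{lemma}\label{lem:normal}
Let $\cN$ be closed and symmetric. Given a subfamily of $\cN$ that is optimal for $F$, one can find in polynomial time a subfamily of $\cN$ that is normal for $F$.
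\end{lemma}

The proof is in Appendix~\ref{app:uncross}. Call a pair $X$ {\em small} if $|X^-|\le|X^+|$, and let $s(\cP)$ be the number of small members of $\cP$. Every pair below a small pair is small. We can now state the key proposition.

\begin{proposition}\label{prop:key}
Suppose that $\tau(F)>0$ and that no link is safe for $F$. Let $\cP$ be normal for $F$. Then there are a link $e$ and a family $\cP'$ normal for $F+e$ such that
\[
\tau(F+e)=\tau(F)-1\qquad\text{and}\qquad s(\cP')<s(\cP).
\]
\end{proposition}

\begin{example}
Let $G$ have $n\ge3$ vertices and no edges, and let $k=1$. The $n$ pairs $(\{v\},V\setminus\{v\})$ form a normal family. While there are at least three components, no link is safe, and joining two components merges two members of the family. Here $\tau_1(G)/2=n/2$, $\opt_1(G)=n-1$, and $\tau_2(G)/2=n$. Hence $\tau_{k+1}$ cannot be replaced by $\tau_k$ in Theorem~\ref{thm:main}.
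\end{example}

\section{Instances without Safe Links}\label{sec:blocked}

In this section and the next, $F$ and $\cP$ are as in Proposition~\ref{prop:key}. We write $q=q_F$ and $m=\tau(F)$. The members of $\cP$ are called {\em hubs}, and their mirrors are called {\em cohubs}. By (\ref{eq:normal}), no two of these pairs cross.

A pair $X$ is {\em middle} if every hub $P$ dependent with $X$ satisfies $P\le X$, and every cohub $Q$ dependent with $X$ satisfies $X\le Q$. Let $\cM$ be the family of middle pairs. It is symmetric and contains all hubs and cohubs. The following lemma is also proved in Appendix~\ref{app:uncross}.

\begin{lemma}\label{lem:closed}
\textup{(a)} The family $\cM$ is closed. \textup{(b)} If $X$ and $Y$ are dependent and $Z$ crosses neither of them, then $Z$ crosses neither $X\wedge Y$ nor $X\vee Y$.
\end{lemma}

\subsection{A Dual Solution for Each Link}

Fix a multiset $D$ of $m$ arcs that covers $q$ on all pairs. Its reverse $\bar D$ is also such a cover. Let $S=D+\bar D$.

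The hubs form an independent family of value $m$, and so do the cohubs. Therefore, if at most $m$ arcs cover $q$ on $\cM$, then there are exactly $m$ of them, each lies in exactly one hub and one cohub, and each hub or cohub $X$ contains exactly $q(X)$ of them. For an arc $f$ that lies in a hub and in a cohub, denote these by $P(f)$ and $Q(f)$. Then $P(f)\le Q(f)$, and $Q(f)$ is the mirror of $P(\bar f)$. In particular, $P(f)\ne P(\bar f)$. For $X\in\cM$ we have
\begin{equation}\label{eq:between}
f\in X\iff P(f)\le X\le Q(f).
\end{equation}

\begin{lemma}\label{lem:cert}
Let $f\in D$, and let $e$ be its link. Then $\tau(F+e)=m-1$, and $\cM$ has a subfamily that is optimal for $F+e$.
\end{lemma}

\begin{proof}
Since $D-f$ covers $q_{F+e}$, we have $\tau(F+e)\le m-1$. Suppose that the lemma fails. By Theorem~\ref{thm:FJ}, at most $m-2$ arcs cover $q_{F+e}$ on $\cM$. Adding $f$ and $\bar f$ gives a cover $D_1$ of $q$ on $\cM$ with $m$ arcs. We construct a safe link from $D_1$.

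For a hub $P$, let $T_P$ be the multiset of tails of the arcs of $D$ in $P$. It consists of $q(P)$ vertices of $P^-$. Modify $D_1$ as follows. For each hub $P$, give the arcs in $P$ new tails, using each element of $T_P$ once. Likewise, give the arcs in $\bar P$ new heads, using each element of $T_P$ once. An arc $g$ is replaced by an element of $P(g)^-\times Q(g)^+$, which is an arc with the same hub and cohub. Let $D_2$ be the resulting multiset. Take $a\in T_{P(f)}$ and $b\in T_{P(\bar f)}$. Since $P(f)\ne P(\bar f)$, we can arrange that $f$ becomes $(a,b)$ and $\bar f$ becomes $(b,a)$.

We claim that $D_2$ covers $q$ on all pairs. Otherwise, choose a pair $Z$ with $D_2(Z)<q(Z)$ that crosses as few hubs and cohubs as possible. Suppose that $Z$ crosses a hub or cohub $X$. Since $D_2(X)=q(X)$, one of $Z\wedge X$ and $Z\vee X$ is also violated, by (\ref{eq:sub}) and supermodularity. This pair does not cross $X$, so Lemma~\ref{lem:closed}(b) contradicts the choice of $Z$. Hence $Z$ crosses no hub or cohub, and one of the following holds.
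\begin{itemize}
\item $Z$ is middle. Then $D_2(Z)=D_1(Z)$ by (\ref{eq:between}).
\item $Z$ is strictly below a hub. Since the hubs are independent, no hub is below $Z$. Thus an arc of a hub $P$ lies in $Z$ if and only if $Z\le P$ and its tail is in $Z^-$. This gives $D_2(Z)=D(Z)$.
\item $Z$ is strictly above a cohub. Symmetrically, $D_2(Z)=\bar D(Z)$.
\end{itemize}
Each case gives $D_2(Z)\ge q(Z)$, which proves the claim. Removing $(a,b)$ and $(b,a)$ from $D_2$ now shows that $ab$ is safe, a contradiction.
\end{proof}

Define a weight $z$ on the arcs: $z(g)$ is the multiplicity in $F$ of the link of $g$, plus half the multiplicity of $g$ in $S$. Then
\begin{equation}\label{eq:z}
z(X)=F(X)+\tfrac12S(X)\ge p(X)\qquad\text{for every pair }X.
\end{equation}
Call $X$ {\em tight} if equality holds. A tight pair contains an even number of arcs of $S$, namely $2q(X)$. If two tight pairs are dependent, then (\ref{eq:sub}) shows that their meet and join are tight and that no arc of $S$ is lost. Call a pair {\em active} if it is tight and middle and contains an arc of $S$. Hubs are active, and so are the mirrors of active pairs.

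\begin{lemma}\label{lem:exact}
Let $f\in D$ have link $e$, and let $\cI\subseteq\cM$ be normal for $F+e$. Then the members of $\cI$ are active and contain neither $f$ nor $\bar f$. Every other arc of $S$ lies in exactly one of them. Moreover, $S$ has no repeated arc.
\end{lemma}

\begin{proof}
Let $c,\bar c\in\{0,1\}$ be the numbers of members of $\cI$ containing $f$ and $\bar f$, respectively. Then
\[
m-1+c+\bar c=\sum_{X\in\cI}q(X)\le\sum_{X\in\cI}D(X)\le m-1+c ,
\]
so $\bar c=0$. The same computation for $\bar D$ gives $c=0$. Equality holds throughout both computations. Hence the members are tight, and every arc of $D-f$ and of $\bar D-\bar f$ lies in exactly one member. In particular, none of these arcs is a copy of $f$ or $\bar f$. Since $q$ is positive on the members, they are active. Finally, such a family $\cI$ exists for every $f\in D$ by Lemmas~\ref{lem:normal} and~\ref{lem:cert}, so no arc of $S$ is repeated.
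\end{proof}

Thus $S$ consists of the two orientations of $m$ distinct links. Let $L$ be the set of these links.

\subsection{Mates}

Let $f,g\in S$ be distinct. We call $g$ a {\em tail-mate} of $f$ if $P(g)=P(f)$, and a {\em head-mate} of $f$ if $Q(g)=Q(f)$. Reversing both arcs exchanges the two notions, and $\bar f$ is not a mate of $f$. If $Y$ is middle and $f\notin Y$, then
\begin{equation}\label{eq:mate}
\begin{aligned}
Y\text{ contains a tail-mate of }f&\ \Longrightarrow\ Y^+\cap Q(f)^+=\emptyset,\\
Y\text{ contains a head-mate of }f&\ \Longrightarrow\ Y^-\cap P(f)^-=\emptyset.
\end{aligned}
\end{equation}
Indeed, in the first case $P(f)\le Y$, so both $Y^-$ and $Q(f)^-$ contain $P(f)^-$. If $Y^+$ met $Q(f)^+$, we would have $Y\le Q(f)$ and hence $f\in Y$. The second case is symmetric.

\begin{lemma}\label{lem:mates}
No active pair contains an arc $f\in S$, a tail-mate $g$ of $f$, and a head-mate $h$ of $f$. Here $g=h$ is allowed.
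\end{lemma}

\begin{proof}
Suppose that $X$ is such a pair. Take a family as in Lemma~\ref{lem:exact} for the link of $f$, and let $Y$ and $Y'$ be its members containing $g$ and $h$, respectively. By (\ref{eq:mate}), the head of $h$ is not in $Y^+$. The tight pairs $X$ and $Y$ are dependent, so $h$ is not lost, and its tail $u$ is in $Y^-$. Symmetrically, the head $v$ of $g$ is in $(Y')^+$. Now $(u,v)$ lies in both $Y$ and $Y'$, so $Y=Y'$. This contradicts $h\notin Y$.
\end{proof}

\subsection{Small Pairs}

We next show that two small active pairs whose first sets meet are dependent, apart from one boundary case. An active pair $X$ is {\em exceptional} if $|X^-|=|X^+|$, $p(X)=1$, and the two arcs of $S$ in $X$ have the same tail.

\begin{lemma}\label{lem:small}
Let $X$ and $Y$ be independent small active pairs, and let $a\in X^-\cap Y^-$. Then both are exceptional, and all arcs of $S$ in them have tail $a$.
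\end{lemma}

\begin{proof}
Put $\sigma(X)=|X^+|-z(\{a\}\times X^+)$, and define $\sigma(Y)$ in the same way. The sets $X^+$ and $Y^+$ are disjoint, so (\ref{eq:z}) for the pair $(\{a\},X^+\cup Y^+)$ gives
\[
\sigma(X)+\sigma(Y)\le d-1.
\]
If $X^-=\{a\}$, then tightness gives $\sigma(X)=d-1>(d-1)/2$. Otherwise, (\ref{eq:z}) for $(X^-\setminus\{a\},X^+)$ and the tightness of $X$ give $z(\{a\}\times X^+)\le1$. Since $X$ is small and $p(X)\ge q(X)\ge1$, we get
\[
\sigma(X)\ \ge\ |X^+|-1\ \ge\ \frac{d+p(X)}2-1\ \ge\ \frac{d-1}2 .
\]
The same holds for $Y$, so all these inequalities are equalities. Thus $|X^-|=|X^+|$, $p(X)=1$, and $z(\{a\}\times X^+)=1=z(X)$, and likewise for $Y$.
\end{proof}

Call a pair {\em low} if it is small and active but not exceptional. The mirror of an exceptional pair is not exceptional, because $S$ has no repeated arc. We therefore have the following two properties.
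\begin{description}
\item[(L1)] If $X$ is active, then $X$ or $\bar X$ is low.
\item[(L2)] If $X$ is low, $Y$ is small and active, and $X^-\cap Y^-\ne\emptyset$, then $X$ and $Y$ are dependent.
\end{description}

\begin{lemma}\label{lem:clean}
For each $e\in L$, there is a family $\cP_e\subseteq\cM$, normal for $F+e$, such that no hub is below two small members of $\cP_e$.
\end{lemma}

\begin{proof}
Start with a family in $\cM$ that is normal for $F+e$, which exists by Lemmas~\ref{lem:normal} and~\ref{lem:cert}. Suppose that a hub $P$ is below two small members $X$ and $Y$. By Lemma~\ref{lem:small}, they are exceptional and $P^-$ consists of a single vertex $a$. Replace them by $Z=(\{a\},X^+\cup Y^+)$. Then $P\le Z$, $Z\le X$, $Z\le Y$, and every arc of $Z$ is in $X$ or $Y$. In particular, the new family is independent.

Since $p(X)=p(Y)=1$ and $q_{F+e}$ is positive on $X$ and $Y$, no link of $F+e$ is counted by $X$ or $Y$. As $|X^+|=|Y^+|=(d+1)/2$, we have $q_{F+e}(Z)=2$. Hence the new family is optimal.

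A pair dependent with $Z$ is dependent with $X$ or $Y$. If this pair is a cohub, or the mirror of another member of the new family, then it is above $X$ or $Y$, and hence above $Z$. This gives (\ref{eq:normal}), since $P_1\le\bar P_2$ is equivalent to $P_2\le\bar P_1$. If the pair is a hub, then it is below $X$ or $Y$ and has $a$ in its first set. It is then dependent with $P$, so it equals $P$. Thus $Z$ is middle.

Each replacement decreases the size of the family, so repeating it gives $\cP_e$.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:proof}

For each $e\in L$, fix any family $\cP_e$ as in Lemma~\ref{lem:clean}. We show that $s(\cP_e)<s(\cP)$ for some $e\in L$, which proves the proposition. Assume to the contrary that
\begin{equation}\label{eq:nodrop}
s(\cP_e)\ge s(\cP)\qquad\text{for every }e\in L.
\end{equation}

Each small member of $\cP_e$ is active, so there is a hub below it, and every such hub is small. No hub is below two small members. Thus (\ref{eq:nodrop}) forces a bijection: each small hub is below exactly one small member of $\cP_e$, and it is the only hub below that member.

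For $f\in S$ with link $e$ and with $P(f)$ small, let $Z_f$ be the small member of $\cP_e$ above $P(f)$. Then $Z_f$ is active, $f\notin Z_f$, and every arc of $S$ in $Z_f$ is a tail-mate of $f$.

\subsection{Consequences of Parity}

\begin{claim}
Every hub is low. In particular, $Z_f$ is defined for all $f\in S$.
\end{claim}

\begin{proof}
Otherwise, some cohub $Q$ is low by (L1). Take $f\in S$ in $Q$. The hub $P(f)\le Q$ is small, so $Z_f$ is defined, and it is dependent with $Q$ by (L2). Hence $P(f)\le Z_f\le Q$, which contradicts $f\notin Z_f$.
\end{proof}

\begin{claim}\label{clm:parity}
Let $U$ be a low pair containing $f\in S$. Let $Z$ be an active pair with $P(f)\le Z\le Z_f$ and $f\notin Z$. Then $U$ contains a tail-mate of $f$ that is not in $Z$.
\end{claim}

\begin{proof}
By (L2), $U$ and $Z$ are dependent, so $U\wedge Z$ is tight and middle. The only hub below $U\wedge Z$, or below $Z$, is $P(f)$. Thus the arcs of $S$ in $U\wedge Z$ are exactly the arcs of $S\cap P(f)$ that lie in $U$ or in $Z$. Both $U\wedge Z$ and $Z$ contain an even number of arcs of $S$. Hence an even number of arcs of $S\cap P(f)$ lie in $U$ but not in $Z$, and $f$ is one of them.
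\end{proof}

\begin{claim}\label{clm:low}
Let $X$ be an active pair containing $f\in S$. Exactly one of $X$ and $\bar X$ is low. In the first case, $X$ contains a tail-mate and no head-mate of $f$. In the second case, it contains a head-mate and no tail-mate of $f$. Moreover, every small active pair is low.
\end{claim}

\begin{proof}
If $X$ is low, then it contains a tail-mate of $f$ by Claim~\ref{clm:parity} with $Z=Z_f$. If $\bar X$ is low, then $X$ contains a head-mate of $f$ by symmetry. Together with (L1) and Lemma~\ref{lem:mates}, this proves all but the last assertion.

Suppose that $X$ is exceptional, with arcs $f,g\in S$. Both $P(f)$ and $P(g)$ are below $X$ and have the common tail of $f$ and $g$ in their first sets. They are therefore dependent, and hence equal. So $X$ contains a tail-mate of $f$ although $\bar X$ is low, a contradiction.
\end{proof}

Call two arcs of $S$ {\em equivalent} if they lie in the same low pairs.

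\begin{claim}\label{clm:class}
Every equivalence class has at least two arcs.
\end{claim}

\begin{proof}
Let $f\in S$. First, the low pairs containing $f$ are closed under joins. Indeed, the join of two of them is active and contains $f$. By (\ref{eq:sub}) it contains no head-mate of $f$, so it is low by Claim~\ref{clm:low}. Since $P(f)$ is such a pair, there is a greatest one, say $U$.

Second, the low pairs that contain a tail-mate of $f$ but not $f$ are closed under meets. Indeed, two of them are above $P(f)$, so they are dependent by (L2). Their meet is small, tight, and middle. It contains their tail-mates of $f$, and it does not contain $f$. It is therefore low by Claim~\ref{clm:low}. Since $Z_f$ is such a pair, there is a least one, say $Z$, and $P(f)\le Z\le Z_f$.

By Claim~\ref{clm:parity}, there is a tail-mate $g$ of $f$ with $g\in U$ and $g\notin Z$. Let $X$ be low. If $f\in X$, then $P(g)=P(f)\le X\le U\le Q(g)$, and so $g\in X$. If $g\in X$ and $f\notin X$, then $P(g)\le Z\le X\le Q(g)$, which contradicts $g\notin Z$. Thus $f$ and $g$ are equivalent.
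\end{proof}

\subsection{The Sum of the Dual Solutions}

For $e\in L$, let $\mathcal H_e$ be the multiset consisting of the members of $\cP_e$ and their mirrors. For $f\in S$, let $\ell_e(f)$ be the number of low members of $\mathcal H_e$ that contain $f$.

\begin{claim}\label{clm:sum}
For every $f\in S$, we have $\sum_{e\in L}\ell_e(f)=m-1$.
\end{claim}

\begin{proof}
Let $\Lambda$ be the vector space of real functions on $S$ that are constant on equivalence classes. It contains each $\ell_e$ and the constant function $\mathbf 1$. Since $|S|=2m$, Claim~\ref{clm:class} gives $\dim\Lambda\le m$. Define a linear map $T:\Lambda\to\mathbf R^L$ by letting the value of $T\lambda$ at the link of $f$ be $\lambda(f)+\lambda(\bar f)$.

By Claim~\ref{clm:low}, a member of $\mathcal H_e$ is low exactly when its mirror is not. Hence $\ell_e(f)+\ell_e(\bar f)$ is the number of all members of $\mathcal H_e$ containing $f$. By Lemma~\ref{lem:exact}, this number is $0$ if $e$ is the link of $f$, and $2$ otherwise. That is,
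\[
T(\mathbf 1-\ell_e)=2\chi_e\qquad(e\in L),
\]
where $\chi_e$ is the unit vector of $e$. Therefore $T$ is surjective. Since $\dim\Lambda\le m=|L|$, it is also injective. The functions $\sum_{e\in L}(\mathbf 1-\ell_e)$ and $\mathbf 1$ have the same image under $T$, so they are equal.
\end{proof}

\subsection{An Extremal Arc}

\begin{claim}\label{clm:ext}
There is an arc $f\in S$ such that every low pair containing $f$ contains all tail-mates of $f$.
\end{claim}

\begin{proof}
Choose an arc $f\in S$ and an active pair $Y$ that contains a head-mate $h$ of $f$ but not $f$, so that $|Y^+|$ is minimum. A choice exists, because the mirror of $Z_{\bar f}$ is such a pair for any $f$. Put $Q=Q(f)$, and note that $Y\le Q$.

Let $U$ be a low pair containing $f$. We show that
\begin{equation}\label{eq:size}
|U^-|<|Y^+|.
\end{equation}
This suffices. Indeed, if $U$ missed a tail-mate $g$ of $f$, then $\bar U$ would contain the head-mate $\bar f$ of $\bar g$ but not $\bar g$, and (\ref{eq:size}) would contradict the minimality of $|Y^+|$.

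By Claim~\ref{clm:low}, $U$ contains a tail-mate $g$ of $f$. By (\ref{eq:mate}), the tail of $g$ is not in $Y^-$. Suppose that $U$ and $Y$ are dependent. Since $g$ is not lost, its head is in $Y^+$. The heads of $f$ and $h$ are in $Q^+\subseteq U^+\cap Y^+$. Thus the active pair $U\vee Y$ contains $f$, $g$, and $h$, contrary to Lemma~\ref{lem:mates}. Hence $U$ and $Y$ are independent. As their second sets both contain $Q^+$, we have $U^-\cap Y^-=\emptyset$.

Let $W=U^-\times Q^+$, which is the set of arcs common to $U$ and $Q$. Since $U$ contains no head-mate of $f$, the only arc of $S$ in $W$ is $f$. It follows that $z(W)$ is not an integer, and that the head of $g$ lies in $U^+\setminus Q^+$. Thus $(U^-,U^+\setminus Q^+)$ is a pair. By (\ref{eq:z}) for this pair and the tightness of $U$, we get $z(W)\le|Q^+|$, and therefore
\[
z(W)<|Q^+|.
\]
Finally, $(Y^-\cup U^-,Q^+)$ is a pair, because $Y^-\cup U^-\subseteq Q^-$. By (\ref{eq:z}) for this pair and the tightness of $Y$,
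\[
|Y^-|+|U^-|+|Q^+|-d\ \le\ z(Y)+z(W)\ <\ |Y^-|+|Y^+|-d+|Q^+|.
\]
This proves (\ref{eq:size}).
\end{proof}

Take $f$ as in Claim~\ref{clm:ext}, and let $e_0$ be its link. The pair $Z_f\in\cP_{e_0}$ is low and contains a tail-mate $g$ of $f$. Hence $\ell_{e_0}(g)\ge1$, whereas $\ell_{e_0}(f)=0$. By Claim~\ref{clm:ext}, we also have $\ell_e(g)\ge\ell_e(f)$ for every $e\in L$. Therefore
\[
\sum_{e\in L}\ell_e(g)>\sum_{e\in L}\ell_e(f),
\]
which contradicts Claim~\ref{clm:sum}. So (\ref{eq:nodrop}) is false, and Proposition~\ref{prop:key} is proved. \qed

\section{Algorithm}\label{sec:algo}

We use the following algorithmic form of Theorem~\ref{thm:FJ}, which is proved in Appendix~\ref{app:lp}.

\begin{lemma}\label{lem:lp}
Let $\cN$ be the family of all pairs, or the family of middle pairs for a given normal family. Let $q(X)=p(X)-D_0(X)$ for a given multiset $D_0$ of arcs. An independent family $\cI\subseteq\cN$ maximizing $\sum_{X\in\cI}q(X)$ can be found in polynomial time.
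\end{lemma}

Taking for $D_0$ both orientations of the links of $F$, we can compute $\tau(F)$ and test whether a link is safe. We can also compute a minimum cover of $q_F$, by repeatedly adding to $D_0$ an arc that decreases the optimal value by one.

The algorithm starts with $F=\emptyset$ and a normal family $\cP=\cP_0$, found by Lemmas~\ref{lem:lp} and~\ref{lem:normal}. While $\tau(F)>0$, it performs one of the following steps.
\begin{description}
\item[Safe step.] If there is a safe link $e$, add it to $F$, and delete from $\cP$ the members on which $q_F$ has become zero.
\item[Lossy step.] Otherwise, compute a minimum cover $D$ of $q_F$ and its set $L$ of links. For each $e\in L$, compute $\cP_e$ by Lemmas~\ref{lem:lp} and~\ref{lem:normal} and the replacements in the proof of Lemma~\ref{lem:clean}. Choose $e$ with $s(\cP_e)<s(\cP)$, add it to $F$, and replace $\cP$ by $\cP_e$.
\end{description}

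\begin{proof}[Proof of Theorem~\ref{thm:main}]
The family $\cP$ is always normal for $F$. For a lossy step this holds by construction, and Section~\ref{sec:proof} shows that a suitable $e$ exists. In a safe step, the value of each member decreases by at most one and the total value decreases by at most two. Since $\tau(F)$ decreases by two, the family remains optimal, and it is normal after the deletion.

Each step takes polynomial time and decreases $\tau(F)$. Initially $\tau(F)=\tau_k(G)\le n^2$ by (\ref{eq:weak}). Hence the algorithm stops in polynomial time, and then $G+F$ is $k$-connected.

A safe step does not increase $s(\cP)$, and a lossy step decreases it. So there are at most $|\cP_0|$ lossy steps. A safe step decreases $\tau(F)$ by two and a lossy step decreases it by one. Therefore
\[
2|F|\ \le\ \tau_k(G)+|\cP_0|\ =\ \sum_{P\in\cP_0}\big(p_k(P)+1\big)\ =\ \sum_{P\in\cP_0}p_{k+1}(P)\ \le\ \tau_{k+1}(G).
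\]
Repeated links in $F$, if any, can be discarded. The remaining inequalities of the theorem follow from (\ref{eq:weak}) and the feasibility of $F$.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

We have shown that one unit of connectivity pays for the whole difference between the undirected augmentation problem and its directed relaxation. The exact problem remains open. By Theorem~\ref{thm:main}, the best connectivity for a given budget is one of two consecutive integers that can be computed in polynomial time, and it remains to decide between them. This decision contains the square-free $2$-matching problem.

The algorithm uses the ellipsoid method only in Lemma~\ref{lem:lp}. It may be possible to use the combinatorial algorithm of V\'egh and Bencz\'ur~\cite{VB} there instead. Another question is whether Theorem~\ref{thm:main} extends to vertex-induced costs $c(uv)=c(u)+c(v)$, for which the directed problem is also tractable~\cite{FJ}.

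\appendix

\section{Proofs of Lemmas~\ref{lem:normal} and~\ref{lem:closed}}\label{app:uncross}

Put $w(X)=(|X^-|-|X^+|)^2$. The function $|X^-|-|X^+|$ is modular and strictly increasing in the order of pairs. Hence $w$ is supermodular, with strict inequality for crossing pairs. Note that $w(X)<n^2$, and that an independent family has fewer than $n^2$ members.

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
Let $\mathcal H$ be the multiset consisting of the given members and their mirrors. Every arc lies in at most two of its members, and its total $q_F$-value is $2\tau(F)$. While two members $X$ and $Y$ cross, replace the four distinct members $X,Y,\bar X,\bar Y$ by $X\wedge Y$, $X\vee Y$, and their mirrors. This keeps $\mathcal H$ symmetric and inside $\cN$. It does not decrease the total value, and it does not increase the number of members containing any arc. It increases the total $w$-value, so there are at most $2n^4$ replacements. At the end, delete the members with $q_F\le0$.

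Now dependent members are comparable, and there is no chain of three members, counted with multiplicity. Let $\cP$ consist of one copy of each minimal member. Both $\cP$ and the remaining members form independent families. Their values sum to at least $2\tau(F)$, so $\cP$ is optimal. Condition (\ref{eq:normal}) holds because $\bar P_2\in\mathcal H$ and $P_1$ is minimal in $\mathcal H$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closed}]
By symmetry, it suffices to consider meets. Let $X$ and $Y$ be dependent, and let $Z$ be dependent with $X\wedge Y$. Then $Z^-$ meets $X^-\cap Y^-$, and we may assume that $Z$ is dependent with $X$. Observe that if $Z\le X$, then $Z^+\supseteq X^+$ meets $Y^+$, so $Z$ is dependent with $Y$ as well.

(a) Let $X$ and $Y$ be middle. If $Z$ is a cohub, then $X\wedge Y\le X\le Z$. If $Z$ is a hub, then $Z\le X$, and the observation gives $Z\le Y$. Thus $Z\le X\wedge Y$.

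(b) If $X\le Z$, then $X\wedge Y\le Z$. Otherwise $Z\le X$, and $Z$ is comparable with $Y$ by the observation. If $Y\le Z$, then $X\wedge Y\le Z$. If $Z\le Y$, then $Z\le X\wedge Y$.
\end{proof}

\section{Proof of Lemma~\ref{lem:lp}}\label{app:lp}

Let $q'=q+n^{-4}w$, where $w$ is as in Appendix~\ref{app:uncross}. Consider the following dual linear programs, where $x$ is indexed by the arcs and $y$ by $\cN$:
\begin{align*}
&\min\Big\{\sum_f x(f)\ \Big|\ x\ge0,\ x(X)\ge q'(X)\text{ for all }X\in\cN\Big\},\\
&\max\Big\{\sum_X q'(X)\,y(X)\ \Big|\ y\ge0,\ \sum_{X\ni f}y(X)\le1\text{ for all arcs }f\Big\}.
\end{align*}

We first solve the separation problem for the first program. Fix an arc $(a,b)$ and consider the members of $\cN$ that contain it. Encode $X$ by the disjoint union of $X^-$ and $V\setminus X^+$. Meets and joins then become intersections and unions, and $x(X)-q'(X)$ is submodular.

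The pairs containing $(a,b)$ are described by $a\in X^-$, $b\in X^+$, and the implications $u\in X^-\Rightarrow v\notin X^+$ for $u=v$ or $uv\in E$. For middle pairs, each hub $P$ adds the following implications.
\begin{itemize}
\item If $b\notin P^+$, then $P\le X$ is impossible, so $X$ must be independent of $P$. We require $u\in X^-\Rightarrow v\notin X^+$ for all $(u,v)\in P$.
\item If $b\in P^+$, then $X$ is dependent with $P$ exactly when $X^-$ meets $P^-$. We require $u\in X^-\Rightarrow u'\in X^-$ and $u\in X^-\Rightarrow v\notin X^+$ for all $u,u'\in P^-$ and $v\notin P^+$.
\end{itemize}
The cohubs add the symmetric implications. We thus obtain an explicitly described ring family, over which a submodular function can be minimized in polynomial time~\cite{GLS}. Doing this for every arc solves the separation problem. The ellipsoid method therefore finds in polynomial time an optimal dual solution $y$ with support of polynomial size~\cite{GLS}.

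No two members of the support cross. Otherwise, moving some weight from them to their meet and join would keep $y$ feasible by (\ref{eq:sub}) and would increase its value. Every chain has $y$-weight at most one, because its members share an arc. For $X$ in the support, let $\eta(X)$ be the maximum weight of a chain strictly below $X$. Assign to $X$ the interval $[\eta(X),\eta(X)+y(X))\subseteq[0,1)$. Comparable members receive disjoint intervals. Hence, for each $\theta\in[0,1)$, the members whose intervals contain $\theta$ form an independent family $\cI_\theta$.

There are polynomially many distinct families $\cI_\theta$, and their average $q'$-value over $\theta$ is the optimum of the linear programs. This optimum is at least the largest $q$-value of an independent subfamily of $\cN$. Take $\cI_\theta$ with the largest $q'$-value. Its $q$-value is an integer that differs from its $q'$-value by less than one, so it is the largest possible. \qed

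\end{document}
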